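\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsfonts, amsthm, url, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\FF{\mathbb{F}}
\def\DD{\mathbb{D}}
\def\TT{\mathbb{T}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\bG{\mathbf{G}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fb{\mathfrak{b}}
\def\fn{\mathfrak{n}}
\def\ft{\mathfrak{t}}
\def\fm{\mathfrak{m}}
\def\gr{\operatorname{gr}}
\def\ini{\operatorname{in}}
\def\ad{\operatorname{ad}}
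\def\Hom{\operatorname{Hom}}
\def\la{\mathrm{la}}
\def\rig{\mathrm{rig}}

\title{On Properness of Eigenvarieties for Definite Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Under a mild condition on $p$, we show that the eigenvariety of any reductive group that is compact at infinity is proper over weight space, provided that the Hecke eigenspaces in completed cohomology have infinitesimal characters. This follows from a gap principle for the slopes of congruent Banach representations.
\end{abstract}

\section{Introduction}
Coleman and Mazur \cite{CM} asked whether the eigencurve can have a hole, that is, whether a family of finite slope eigenforms over a punctured disk can acquire infinite slope at the puncture. Following Buzzard and Calegari, an eigenvariety without such holes is called \emph{proper} over weight space. After the special cases in \cite{BC} and \cite{Cal}, Diao and Liu proved that the eigencurve is proper, first under a Diophantine condition on the weight \cite{DL13} and then in general \cite{DL16}. Ye \cite{Ye} gave a second proof. For Hilbert eigenvarieties there are partial results of Hattori \cite{Hat} and Zhu \cite{Zhu}. These works use either the geometry of modular varieties or the crystalline periods of two-dimensional Galois representations, and we know of no result in the literature beyond $\mathrm{GL}_2$.

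Here we consider the question for definite groups of arbitrary rank and type.

Let $\bG$ be a connected reductive group over $\QQ$, not a torus, which is quasi-split at $p$ and has $\bG(\mathbb{R})$ compact. Put $G=\bG(\Qp)$, and let $d$ be the dimension of the flag variety. For a tame level $K^p$, the completed cohomology
\[
\Pi=C\bigl(\bG(\QQ)\backslash \bG(\mathbb{A}_f)/K^p,\,E\bigr)
\]
is an admissible unitary Banach representation of $G$ over a $p$-adic field $E$. It carries a commuting action of the integral spherical Hecke algebra $\TT$ away from $p$ and the level. Let $w:\cE\to\cW$ be the eigenvariety with its weight map (see \S\ref{sec:global}).

We call $p$ \emph{mild} if it is a good prime for the root system of $\bG$, and the adjoint group of $\bG_{\Qp}$ is a product of groups $\mathrm{Res}_{F/\Qp}H$ with $H$ unramified over $F$. The fields $F$ may be ramified. All but finitely many primes are mild. We say that an admissible Banach representation $\Pi_0$ of $G$ has property $(*)$ if at least one of the following holds:
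\begin{enumerate}
\item[(1)] the Gelfand--Kirillov dimension of $\Pi_0$ is at most $d$;
\item[(2)] $p$ is mild, and the locally analytic vectors $\Pi_0^{\la}$ are killed by an ideal of finite codimension in the center $Z(\fg)$ of the enveloping algebra.
\end{enumerate}

Let $\DD$ be the closed unit disk and $\DD^*=\DD\setminus\{0\}$. Along a morphism $\DD^*\to\cE$ the eigenvalues of $\TT$ are bounded functions. They therefore extend to $\DD$, and define an eigensystem $\lambda_0$ at the origin. Our main theorem is the following.

\begin{theorem}\label{main}
Let $\psi:\DD^*\to\cE$ be a morphism such that $w\circ\psi$ extends to $\DD$. If the eigenspace $\Pi[\lambda_0]$ has property $(*)$, then $\psi$ extends uniquely to a morphism $\DD\to\cE$.
\end{theorem}

Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS25} conjecture that every Hecke eigenspace has an infinitesimal character. They show how to deduce this from the existence of Galois representations with the expected Hodge--Tate weights. A precise form of the latter assumption is stated in \S\ref{sec:rec} as hypothesis (R).

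\begin{cor}\label{cor}
If $p$ is mild and $\bG$ satisfies {\rm(R)}, then $\cE$ is proper over $\cW$.
\end{cor}

There is no condition on the weight or on the residual eigensystem, and (R) says nothing about Frobenius at $p$. Hypothesis (R) is known for definite unitary groups over totally real fields other than $\QQ$ which are quasi-split at the finite places \cite[Theorem 2.3]{Gue}. For definite forms of $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ it follows from \cite{Shi}, where the twisted weighted fundamental lemma is assumed. We do not prove $(*)$ for general $\bG$. For the exceptional groups, then, our result reduces properness at mild primes to the conjecture of \cite{DPS25}, and does not establish it outright.

The proof is representation theoretic. Its first step is taken from \cite{DL13, DL16}: the $U_p$-eigenvalue $\alpha$ also extends to $\DD$, and one has to show that $\alpha(0)\neq0$. If $\alpha(0)=0$, the eigensystems congruent to $\lambda_0$ modulo $p^n$ have slopes of every order of magnitude above $n$. We rule this out by a local theorem, valid for any quasi-split group over $\Qp$. The terms in it are defined in \S\ref{sec:ref}.

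\begin{theorem}\label{gap}
Let $\Pi_0$ be an admissible unitary Banach representation of $G$ with property $(*)$, and let $\kappa_0$ be a weight. Let $\Sigma_n$ be the set of slopes of all refinements, with weight congruent to $\kappa_0$ modulo $p^n$, of all unitary Banach representations congruent to $\Pi_0$ modulo $p^n$. There is an integer $k$ such that, for every sufficiently large $A$ and all $n\geq n_0(A)$, at least one of the intervals
\[
[A^in,\,2A^in],\qquad 1\leq i\leq k,
\]
is disjoint from $\Sigma_n$.
\end{theorem}

To prove it, we attach to a refinement of slope $h$ an element of a completed enveloping algebra of a maximal unipotent subgroup. The dominant terms of this element have degree comparable to $h$. Property $(*)$ and the pigeonhole principle produce differential equations of bounded order which these elements satisfy up to an exponentially small error. Finally, an equation of order $e$ cannot have $e+1$ such approximate solutions of very different degrees.

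In case (2) of $(*)$ we need to pass from the infinitesimal character to a bound on dimension. Whether an infinitesimal character forces Gelfand--Kirillov dimension at most $d$ is asked in \cite[Remark 6.2]{DPS23}. Sorgdrager \cite{Sor} proved this for $\mathrm{GL}_2$ and $p>2$ by computing symbols of Casimir elements. We combine his method with a tangent space estimate to obtain, for general groups, the part of the bound that we need.

\subsection*{Plan of the paper}
Section 2 sets up norms on distribution algebras and relates them to slopes. Section 3 draws the consequences of property $(*)$. In Section 4 we prove Theorem \ref{gap}, Theorem \ref{main} and Corollary \ref{cor}, in that order. The lemma on differential equations is proved in the appendix.

\subsection*{Notations}
The field $E$ is a finite extension of $\Qp$, enlarged when necessary, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We normalize $v_p(p)=1$ and $|p|=p^{-1}$. Logarithms of real numbers are to the base $p$.

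Let $B=TN$ be a Borel subgroup of $G$ and $\overline{B}$ the opposite one, so that $\dim N=d$. Gothic letters denote Lie algebras. Fix a strictly dominant cocharacter $\eta$ of $T$ defined over $\Qp$, and put $s=\eta(p)$ and $\theta=d\eta(1)\in\ft$. The eigenvalues of $\ad\theta$ on $\fn$ are positive integers. Let $J$ be an Iwahori subgroup with $J=J_NJ_{\overline{B}}$, where $J_N=J\cap N$ and $J_{\overline B}=J\cap\overline{B}$. A \emph{weight} is a continuous character $\kappa:J\cap T\to\OO^\times$; we also view it as a character of $J_{\overline B}$.

The norm of a unitary Banach representation $\Pi'$ is taken to be $G$-invariant with values in $|E|$. We write $M(\Pi')$ for the unit ball of its dual. This is a compact torsion-free $\OO[[J]]$-module, which is finitely generated exactly when $\Pi'$ is admissible.

\section{Distribution algebras and refinements}
We use \cite{ST} as a general reference for the algebras $\cD(\cdot)$ of $E$-valued locally analytic distributions.

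\subsection{The norms $\|\cdot\|_\sigma$}\label{sec:norms}
Choose a basis $x_1,\dots,x_r$ of $\fg$ consisting of eigenvectors of $\ad\theta$, such that $x_1,\dots,x_d$ span $\fn$ and the others span $\overline{\fb}$. Choose also rational numbers $\omega_i$ with
\[
\frac{1}{p-1}<\omega_i\leq\frac{p}{p-1}.
\]
Let $\cL$ be the $\Zp$-span of the $x_i$. We are free to multiply the basis by a large power of $p$. So we may assume that $K=\exp\cL$ is a uniform subgroup of $J$, that $[K,K]\subset K^{p^2}$, and that the Campbell--Hausdorff polynomials of $\cL\cap\fn$ have integral coefficients. Put
\[
K_m=\exp(p^m\cL),\qquad N_m=K_m\cap N,\qquad \Lambda=\OO[[K]],\qquad h_i=\exp x_i,\qquad b_i=h_i-1.
\]
Every element of $\cD(K)$ is a unique series in the ordered monomials $b^\nu=b_1^{\nu_1}\cdots b_r^{\nu_r}$, and $\Lambda$ consists of the series with coefficients in $\OO$. The topology of $\cD(K)$ is defined by the norms
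\[
\Bigl\|\sum c_\nu b^\nu\Bigr\|_\sigma=\sup_\nu|c_\nu|\,p^{-\sigma\sum\omega_i\nu_i},\qquad \sigma>0 .
\]
Unless we say otherwise, $\sigma$ is rational and less than $1/4$. Write $\varepsilon$ and $X_i$ for the principal symbols of $\varpi$ and $b_i$. The next lemma is a variant of \cite[Theorem 4.5]{ST}.

\begin{lemma}\label{lem:gr}
The norm $\|\cdot\|_\sigma$ is multiplicative. The associated graded rings are
\[
\gr\Lambda=\FF[\varepsilon,X_1,\dots,X_r],\qquad \gr\cD(K)=\FF[\varepsilon^{\pm1},X_1,\dots,X_r].
\]
\end{lemma}
\begin{proof}
View $\Lambda$ as a quotient of the ring of noncommutative power series in variables of norms $p^{-\sigma\omega_i}$. The quotient norm is submultiplicative and at most $\|\cdot\|_\sigma$. Up to a group element, $b_ib_j-b_jb_i$ has the form $g^{p^2}-1$ with $g\in K$. Its quotient norm is therefore at most $\max(p^{-1},p^{-\sigma p^2\min\omega})$, which is less than $p^{-\sigma(\omega_i+\omega_j)}$. Hence the graded ring for the quotient norm is commutative, and is spanned over $\FF[\varepsilon]$ by ordered monomials. By successive approximation and the uniqueness of the ordered expansion, the two norms agree. This gives $\gr\Lambda$, which is a domain. The rest follows because $\Lambda[1/p]$ is dense in $\cD(K)$.
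\end{proof}

For $m\geq3$, call $\sigma$ \emph{$m$-adapted} if $\frac1{p-1}<p^m\sigma\omega_i<\frac p{p-1}$ for all $i$. These inequalities define a nonempty open subinterval of $(0,p^{1-m})$. Put $t_i=p^mx_i$ and $\beta_i=h_i^{p^m}-1$.

\begin{lemma}\label{lem:adapted}
Let $\sigma$ be $m$-adapted.
\begin{enumerate}
\item[(i)] We have $\|t_i\|_\sigma=\|\beta_i\|_\sigma=p^{-p^m\sigma\omega_i}\geq p^{-2}$. Both $(t^\nu)$ and $(\beta^\nu)$ are orthogonal bases of the completion of $\cD(K_m)$. The same holds for $\cD(N_m)$, using the first $d$ variables.
\item[(ii)] There is a constant $C$ such that every $\mu\in\cD(N_0)$ satisfies
\[
\|\mu\|_\sigma\leq\max_{g}\bigl\|(g\mu)|_{N_m}\bigr\|_\sigma\leq C\|\mu\|_\sigma,
\]
where $g$ runs over representatives of $N_0/N_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The upper bound on $p^m\sigma\omega_i$ shows that $\beta_i=(1+b_i)^{p^m}-1$ has symbol $X_i^{p^m}$. The lower bound shows that $t_i=\log(1+\beta_i)$ has the same symbol. This proves (i).

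The first inequality in (ii) holds because $\mu=\sum_gg^{-1}\bigl((g\mu)|_{N_m}\bigr)$. For the second, note that the $h^\nu$ with $\nu\in[0,p^m)^d$ represent $N_0/N_m$. So $\mu=\sum_\nu b^\nu\mu_\nu$ over the same range, with $\mu_\nu\in\cD(N_m)$, and $\mu|_{N_m}=\sum\pm\mu_\nu$. Looking at symbols, we get $\|\mu\|_\sigma=\max\|b^\nu\|_\sigma\|\mu_\nu\|_\sigma$.
\end{proof}

If $u\in\Lambda$ is nonzero modulo $\varpi$, let $\ini(u)\in\FF[X_1,\dots,X_r]$ be the part of lowest degree of its reduction, where $X_i$ has degree $\omega_i$. For small $\sigma$ this is the symbol of $u$. We call $u$ \emph{nondegenerate} if $\ini(u)$ does not vanish identically on the subspace
\[
Z_0=\{X_{d+1}=\dots=X_r=0\}.
\]

\subsection{Refinements}\label{sec:ref}
For a weight $\kappa$, let $\cA_\kappa$ be the space of locally analytic functions $f:J\to E$ with $f(gb)=\kappa(b)^{-1}f(g)$ for $b\in J_{\overline B}$. The group $J$ acts by left translation. Restriction identifies $\cA_\kappa$ with the locally analytic functions on $J_N$. In this model, let $s_*f$ be the function which equals $f(s^{-1}xs)$ for $x\in sJ_Ns^{-1}$ and vanishes elsewhere.

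\begin{defn}
Let $\Pi'$ be a unitary Banach representation of $G$.
\begin{enumerate}
\item[(i)] A \emph{refinement} of $\Pi'$ of weight $\kappa$ is a nonzero continuous $J$-equivariant map $\iota:\cA_\kappa\to\Pi'$ for which there is $\alpha\in E^\times$ with $s\,\iota(f)=\alpha\,\iota(s_*f)$ for all $f$. Its \emph{slope} is $v_p(\alpha)$.
\item[(ii)] We say that $\Pi'$ is \emph{congruent to $\Pi_0$ modulo $p^n$} if $M(\Pi')/p^n$ is a quotient of the $\OO[[J]]$-module $M(\Pi_0)$.
\end{enumerate}
\end{defn}

For example, a nonzero continuous $G$-map from a locally analytic principal series to $\Pi'$ restricts to a refinement.

The functions supported on $N_0$ form a $K$-stable direct summand of $\cA_\kappa$. Its dual $\cD(N_0)$ is thus a $\cD(K)$-module, and we write $u\cdot\mu$ for this action. Restriction to $N_m$ is $\cD(K_m)$-linear. Transposing a refinement gives a $\Lambda$-linear map
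\[
\Phi:M(\Pi')\longrightarrow\cD(N_0).
\]
It is nonzero, because the $J_N$-translates of the summand span $\cA_\kappa$. We always take $K$ so small that $\kappa(h_i)\equiv1\bmod p$ for $i>d$.

\begin{lemma}\label{lem:action}
For $u\in\cD(K)$ and $\mu\in\cD(N_0)$ we have $\|u\cdot\mu\|_\sigma\leq\|u\|_\sigma\|\mu\|_\sigma$. If $u\in\Lambda$ is nondegenerate, equality holds once $\sigma$ is small enough in terms of $u$.
\end{lemma}
\begin{proof}
One obtains $u\cdot\mu$ from the ordered expansion of the product $u\mu\in\cD(K)$ by replacing $b_i$ with $\kappa(h_i)^{-1}-1$ for $i>d$. This operation does not increase norms. On graded rings it is restriction to $Z_0$.
\end{proof}

The slope can be read off from the quantities
\[
S(\sigma)=\sup_{\xi\in M(\Pi')}\|\Phi(\xi)\|_\sigma .
\]

\begin{lemma}\label{lem:growth}
There is $\sigma_0>0$ with the following property. For $0<\sigma<\sigma'\leq\sigma_0$ there are constants $c,C>0$ such that every refinement of slope $h\geq0$, of every $\Pi'$, satisfies
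\[
ch-C\leq\log S(\sigma)-\log S(\sigma')\leq Ch+C .
\]
\end{lemma}
\begin{proof}
Let $A_0$ be the Banach space of functions on $N_0\cong\Zp^d$ given by restricted power series in the logarithmic coordinates. Let $A_j=\bigoplus_g g\,s_*^jA_0$ with the maximum norm, where $g$ runs over $N_0/s^jN_0s^{-j}$. The space of locally analytic functions on $N_0$ is the direct limit of the $A_j$. Hence the dual seminorms $q_j$ define the Fr\'echet topology of $\cD(N_0)$, as do the norms $\|\cdot\|_\sigma$.

Let $S_j=\sup_\xi q_j(\Phi(\xi))$. This is the operator norm of $\iota$ on $A_j$. Since $\iota(g\,s_*^jf)=\alpha^{-j}g\,s^j\iota(f)$ and $G$ acts by isometries, we have
\[
S_j=p^{jh}S_0 .
\]
In particular $0<S_0<\infty$.

Choose $j$ such that $\|\cdot\|_{1/5}$ is bounded by a multiple of $q_j$. Then choose $\sigma_0<1/5$ such that $q_{j+1}$ is bounded by a multiple of $\|\cdot\|_{\sigma_0}$. We get $\log S(\sigma_0)-\log S(1/5)\geq h-O(1)$. As $\log S$ is a supremum of affine functions, it is convex, and the lower bound follows. For the upper bound, choose $j'$ such that $\|\cdot\|_\sigma$ is bounded by a multiple of $q_{j'}$, and use $S(\sigma')\geq S(\sigma_0)$.
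\end{proof}

\section{Infinitesimal characters}
For a finitely generated $\Lambda$-module $M$, let $\dim M$ be the dimension of the support of $\gr M$ for a good filtration. We may filter $\Lambda$ by the powers of its maximal ideal $\fm$ or by any $\|\cdot\|_\sigma$. In each case the filtration is complete and the graded ring is a polynomial ring. We recall the following facts from \cite{Bj} and \cite[Chapter III]{LvO}.
\begin{enumerate}
\item[(a)] One has $\dim M=r+1-j$, where $j$ is the least integer with $\mathrm{Ext}^j_\Lambda(M,\Lambda)\neq0$. So $\dim M$ does not depend on the filtration, and does not change when $K$ is replaced by $K_m$. The length of $M/\fm^iM$ is $O(i^{\dim M})$.
\item[(b)] (Gabber--Kashiwara.) If all nonzero submodules of $M$ have the same dimension, then the support of $\gr M$ is equidimensional. Filtering by dimension, we see that if $M$ has no nonzero submodule of dimension $\leq i$, then the support has no component of dimension $\leq i$.
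\end{enumerate}
The Gelfand--Kirillov dimension of $\Pi_0$ is $\dim M(\Pi_0)-1$.

Property $(*)$ will be used only through the next proposition.

\begin{prop}\label{prop:small}
Suppose that $\Pi_0$ has property $(*)$. The $x_i$ and $\omega_i$ can be chosen, with $K$ as small as we like, so that the following holds. For every $\xi\in M(\Pi_0)$ there is a nondegenerate $u\in\Lambda$ with $\dim\Lambda u\xi\leq d+1$.
\end{prop}

We need two lemmas. For a left ideal $I\subset\Lambda$, let $\ini(I)$ be the ideal spanned by the $\ini(u)$ with $u\in I\setminus\varpi\Lambda$. The first lemma is close to \cite[\S7]{ST} and \cite{Sor}.

\begin{lemma}\label{lem:initial}
Suppose that $\Lambda/I$ is $\varpi$-torsion-free. For all small $\sigma$ we have $\gr I=\ini(I)[\varepsilon]$ and $\gr(\cD(K)I)=\ini(I)[\varepsilon^{\pm1}]$.
\end{lemma}
\begin{proof}
Choose finitely many $u_i\in I$ such that the $\ini(u_i)$ generate $\ini(I)$, and take $\sigma$ so small that these are their symbols. Let $y\in I$. Division modulo $\varpi$ gives $a_i\in\Lambda$ with $\|a_iu_i\|_\sigma\leq\|y\|_\sigma$ and
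\[
y-\sum a_iu_i\in I\cap\varpi\Lambda=\varpi I .
\]
Repeating this and summing $\varpi$-adically, we write $y=\sum a_i'u_i$ with $\|a_i'u_i\|_\sigma\leq\|y\|_\sigma$. So the symbol of $y$ lies in $\ini(I)[\varepsilon]$. The second equality follows because $I[1/p]$ is dense in $\cD(K)I$.
\end{proof}

For the second lemma, let $H$ be an adjoint semisimple group over $\overline{\FF}$ for which $p$ is good. Let $\cB$ be its flag variety and $\mathbf{m}:T^*\cB\to\fh^*$ the moment map. Its image $\cN$ is the union of the subspaces $\fb^\perp$ over all Borel subalgebras $\fb\subset\fh$. By the Hilbert--Mumford criterion, $\cN$ is the null cone of $\fh^*$.

Let $\cN^\circ\subset\cN$ be the open orbit of regular elements. An element $\chi\in\cN^\circ$ lies in $\fb^\perp$ for exactly one point of $\cB$, and $\fb\cdot\chi=\fb^\perp$. For factors of type $A$ this is a computation with matrices. For the other factors $\fh^*\cong\fh$, and these are the standard properties of regular nilpotent elements in good characteristic \cite{Jan}. It follows that $\fh$ spans the tangent spaces of $T^*\cB$ along $\mathbf{m}^{-1}(\cN^\circ)$. Dually, $d\mathbf{m}$ is injective there. Being proper, injective and unramified over $\cN^\circ$, the map $\mathbf{m}$ is an isomorphism over $\cN^\circ$.

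The estimate below is of the kind known for the global nilpotent cone \cite{Gin} and the nilpotent bicone \cite{ChM}.

\begin{lemma}\label{lem:pencil}
Let $\Omega$ be a finitely generated extension of $\overline{\FF}$. Let $\varphi\in\fh^*\otimes\Omega[z]$ be a polynomial of degree at most $e$ with values in $\cN$. Suppose that $\varphi(0)$ lies in $\cN^\circ$ and is killed by all derivations $\delta$ of $\Omega/\overline{\FF}$. Then the $\Omega$-space of all the $\delta\varphi$ has dimension at most $e\dim\cB$.
\end{lemma}
\begin{proof}
Regard $\varphi$ as a section of $\fh^*\otimes\OO(e)$ on $\mathbb{P}^1_\Omega$. Where it is regular it determines a map to $\cB$, which extends to $b:\mathbb{P}^1_\Omega\to\cB$. Then $\varphi$ is a section of the subbundle $b^*T^*\cB\otimes\OO(e)$. So $\widetilde\varphi=(b,\varphi)$ is a section of $Y\to\mathbb{P}^1$, where $Y$ is the total space of $T^*\cB\boxtimes\OO(e)$. The bundle $\cV=\widetilde\varphi^{\,*}T_{Y/\mathbb{P}^1}$ sits in an exact sequence
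\[
0\to b^*T^*\cB\otimes\OO(e)\to\cV\to b^*T\cB\to0,
\]
so it has degree $e\dim\cB$. It is generically generated by the global sections coming from $\fh$. Hence $\cV=\bigoplus\OO(a_i)$ with all $a_i\geq0$, and the sections of $\cV$ vanishing at $z=0$ form a space of dimension $\sum a_i=e\dim\cB$.

A derivation $\delta$ gives a section $\delta\widetilde\varphi$ of $\cV$, whose image under $d\mathbf{m}$ is $\delta\varphi$. This section vanishes at $z=0$, because $\delta\varphi$ does and $d\mathbf{m}$ is injective there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
In case (1) of $(*)$ we take $u=1$. Assume that we are in case (2).

\emph{Choice of basis.} We use weights of the kind introduced in \cite{Sor}. The Lie algebra $\fg$ is the sum of its center and of ideals $\fh\otimes_WF$. Here $F/\Qp$ is finite, $W$ is the ring of integers of its maximal unramified subfield, and $\fh$ is the Lie algebra of an adjoint semisimple group scheme over $W$, chosen compatibly with $(B,T)$. Let $e$ be the ramification index of $F$ and $\pi$ a uniformizer. Let $(y_l)$ be a $\Zp$-basis of $\fh$ consisting of eigenvectors of $\ad\theta$. For a large integer $a$, the basis vectors in this ideal are
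\[
x_{j,l}=p^a\pi^jy_l\quad(1\leq j\leq e),\qquad\text{with}\quad\omega_{j,l}=\frac1{p-1}+\frac je .
\]
On the center we take $p^a$ times any basis, with $\omega_i=p/(p-1)$.

\emph{Reduction.} Let $M'$ be the largest submodule of $M(\Pi_0)$ of dimension at most $d+1$. The quotient $M(\Pi_0)/M'$ is $\varpi$-torsion-free and has no nonzero submodule of dimension $\leq d+1$. Let $I$ be the annihilator of the image of $\xi$ in it. It suffices to find a nondegenerate element of $I$.

Suppose there is none. Then the zero set of $\ini(I)$ over $\overline{\FF}$ has an irreducible component $Z$ containing $Z_0$. By Lemma \ref{lem:initial} and (b), we have $\dim Z>d$. We will show that $\dim Z\leq d$.

\emph{Symbols.} By \cite[Theorems 5.2 and 7.1]{ST}, the ring $\cD(K)$ is flat over $\Lambda$, and $\cD(K)\otimes_\Lambda M(\Pi_0)$ is the dual of $\Pi_0^{\la}$. Since $\Lambda/I$ is a subquotient of $M(\Pi_0)$, every element of $Z(\fg)$ satisfies a monic polynomial equation over $E$ modulo $\cD(K)I$.

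Take $\sigma=p^{-m}$ with $m$ large. From $x_i=\log(1+b_i)$ we find that $p^mx_i$ has norm $p^{-\omega_i}$ and symbol
\begin{equation}\label{eq:symbol}
X_i^{p^m}\quad\text{if }\omega_i<\frac p{p-1},\qquad\qquad X_i^{p^m}+\bar p\,X_i^{p^{m-1}}\quad\text{if }\omega_i=\frac p{p-1},
\end{equation}
where $\bar p$ is the symbol of $p$. If $x_i$ is central, the leading term of its monic equation dominates for large $m$. By Lemma \ref{lem:initial} the symbol \eqref{eq:symbol} then vanishes on $Z$ identically in $\varepsilon$. So $X_i=0$ on $Z$.

Now fix an ideal $\fh\otimes_WF$ and an embedding $\tau:W\to\OO$, and extend $\tau$ to $F$. Put $\fh_\tau=\fh\otimes_{W,\tau}\OO$, a direct summand of $\fh\otimes_{\Zp}\OO$. Apply $\tau$ to the Eisenstein polynomial of $\pi$ and divide by $Y-\tau(\pi)$. The quotient is $\sum_{j=1}^ec_jY^{j-1}$, where $c_j$ has the same symbol as $\tau(\pi)^{e-j}$. The map
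\[
y\longmapsto y^\tau=p^a\sum_{j=1}^ec_j\,\pi^jy
\]
is a nonzero multiple of an isomorphism from $\fh_\tau[1/p]$ onto an ideal of $\fg\otimes E$.

Let $z$ be the symbol of $\tau(\pi)$, so that $\bar p=c\,z^e$ with $c\in\FF^\times$. Let $X_j^{(q)}$ be the linear form on $\fh\otimes_{\Zp}\FF$ with $y_l\mapsto X_{j,l}^q$. By \eqref{eq:symbol}, for $y\in\fh_\tau$ the element $p^my^\tau$ has norm at most $p^{-p/(p-1)}$, and its image in that graded piece is $\langle\varphi_\tau(z),y\rangle$, where
\[
\varphi_\tau(z)=\Bigl(X_e^{(p^m)}+\sum_{j=1}^{e-1}X_j^{(p^m)}z^{e-j}+c\,X_e^{(p^{m-1})}z^e\Bigr)\Big|_{\fh_\tau}.
\]

By Seshadri's theorem \cite{Ses}, the null cone in the special fiber of $\fh_\tau^*$ is cut out set-theoretically by finitely many homogeneous invariants $P\in\mathrm{Sym}(\fh_\tau)$ of positive degree. Each $P$ gives an element of $Z(\fg)$ which is $P$ evaluated on the $y^\tau$, plus terms of lower degree. The bound $p^{m-p/(p-1)}$ for the norms of the $y^\tau$ tends to infinity with $m$. So for large $m$ only the terms of top degree in the monic equation of this element contribute to the top graded piece. By Lemma \ref{lem:initial}, a power of $P(\varphi_\tau(z))$ lies in $\ini(I)[\varepsilon^{\pm1}]$. Since $z$ is a nonconstant monomial in $\varepsilon$, we conclude that on $Z$ the polynomial $\varphi_\tau$ takes all its values in the null cone. We fix one $m$ for which this holds for all the ideals and all $\tau$.

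\emph{Counting.} Let $\Omega\subset\overline{\FF}(Z)$ be the field generated by the $X_{j,l}^{p^m}$ with $j<e$ and by the $X_{e,l}^{p^{m-1}}$, for all the ideals. Its transcendence degree is $\dim Z$. As $\overline{\FF}$ is perfect, this is also the dimension of the space of derivations of $\Omega/\overline{\FF}$. A derivation $\delta$ is determined by the $\delta\varphi_\tau$.

The coordinates of $\varphi_\tau(0)$ are linear combinations of $p$-th powers in $\Omega$, so every $\delta$ kills them. On $Z_0$ the element $\varphi_\tau(0)$ runs through the whole annihilator of a Borel subalgebra, so it is regular at the generic point of $Z$. Lemma \ref{lem:pencil} now gives
\[
\dim Z\leq\sum e\,[W:\Zp]\dim\cB=d,
\]
where the sum is over the ideals. This is the required contradiction.
\end{proof}

\section{Proof of the main result}

\subsection{The gap principle}
We prove Theorem \ref{gap}. Choose the $x_i$ and $\omega_i$ as in Proposition \ref{prop:small}, with $K$ small enough for $\kappa_0$. Choose finitely many generators $\xi_j$ of the $\Lambda$-module $M(\Pi_0)$, and nondegenerate elements $u_j$ with $\dim\Lambda u_j\xi_j\leq d+1$.

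Take $m$ so large that all $m$-adapted numbers are less than the $\sigma_0$ of Lemma \ref{lem:growth} and give equality in Lemma \ref{lem:action} for every $u_j$. Fix $m$-adapted numbers $\sigma_1<\sigma_2<\sigma_3$. We abbreviate $\|\cdot\|=\|\cdot\|_{\sigma_2}$ and $\Lambda_m=\OO[[K_m]]$. Let $\zeta_1,\dots,\zeta_L$ be the elements $g\,u_j\xi_j$, where $g$ runs over representatives of $N_0/N_m$. If $I_l\subset\Lambda_m$ is the annihilator of $\zeta_l$, then $\dim\Lambda_m/I_l\leq d+1$.

Let $U=U(\fn)\otimes E$, graded by the eigenvalues of $\partial=\ad\theta$. For a series $f=\sum f_j$ with $f_j\in U$ homogeneous of degree $j$, put
\[
|f|_\rho=\sup_j\|f_j\|\,p^{\rho j}\qquad(\rho\in\mathbb{R}).
\]
Let $w_{\max}$ be the largest degree of an $x_i$. Fix $0<\gamma\leq1$ with $\gamma\,w_{\max}\leq p^m(\sigma_2-\sigma_1)\omega_i$ for all $i$. By Lemma \ref{lem:adapted}(i), every $f\in\cD(N_m)$ is such a series, and
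\begin{equation}\label{eq:compare}
|f|_0=\|f\|,\qquad|f|_\gamma\leq\|f\|_{\sigma_1},\qquad|f|_{-2}\leq\|f\|_{\sigma_3}.
\end{equation}
In weight $\kappa$, the algebra $U$ acts on $\cD(N_m)$ by left multiplication, and $\theta$ acts as $\partial-d\kappa(\theta)$.

Fix an integer $R\geq4/\gamma$ and a nonzero multiple $\vartheta\in p^m\cL$ of $\theta$. We construct differential equations by the method of Siegel's lemma.

\begin{lemma}\label{lem:siegel}
There is an integer $e$ with the following property. For every $l$ and every integer $\Delta\geq1$, there are $y\in I_l$ and $P=\sum_{j=0}^ea_j\vartheta^j$, with $a_j\in U$ of degree at most $w_{\max}\Delta$, such that
\[
p^{-3\Delta}\leq\max_j\|a_j\|\leq1,\qquad\|P-p^{-2R\Delta}y\|\leq p^{-4\Delta}.
\]
\end{lemma}
\begin{proof}
Put $Q=R\Delta$. Consider the elements
\[
P=\sum_{j\leq e}\ \sum_{\nu\in\mathbb{N}^d,\ |\nu|\leq\Delta}c_{\nu,j}\,t^\nu\vartheta^j,\qquad c_{\nu,j}\in\mathbb{Z}.
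\]
They satisfy $\|P\|_{\sigma_1}\leq1$. Expand $P$ in the monomials $\beta^\nu$, and let $P^\flat$ be the sum of the terms with $|\nu|<Q$. By Lemma \ref{lem:adapted}(i) and the choice of $\gamma$,
\[
p^{2Q}P^\flat\in\Lambda_m,\qquad\|P-P^\flat\|\leq p^{-\gamma Q}\leq p^{-4\Delta}.
\]
Let $\fm$ be the maximal ideal of $\Lambda_m$, and choose $q$ such that the elements of $\fm^q$ have norm at most $p^{-3}$. Consider the additive map
\[
P\longmapsto p^{2Q}P^\flat\in\Lambda_m/(I_l+\fm^{qQ}).
\]
Its target has at most $p^{C\Delta^{d+1}}$ elements, where $C$ is independent of $e$ and $\Delta$. The number of $P$ with $0\leq c_{\nu,j}<p^\Delta$ is at least $p^{(e+1)\Delta^{d+1}/d!}$. So if $e\geq d!\,C$, two of them have the same image. Let $P$ be their difference.

Some coefficient of $P$ is not divisible by $p^\Delta$, and $\|t^\nu\|\geq p^{-2\Delta}$. This gives the first assertion. Moreover $p^{2Q}P^\flat=y+y'$ with $y\in I_l$ and $\|y'\|\leq p^{-3Q}$, which gives the second.
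\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Put $k=Le+1$. In what follows, $c$ and $C$ denote positive constants that are independent of $A$, of $n$ and of the refinement.

Let $n$ be large, and put $\Delta=\lfloor n/(3R)\rfloor$. For each $l$ choose $P_l$ and $y_l$ as in Lemma \ref{lem:siegel}. Consider a refinement of weight $\kappa$ and slope $h\geq0$, of a representation $\Pi'$, as in the definition of $\Sigma_n$. Lift the images of the $\xi_j$ in $M(\Pi')/p^n$ to elements $\xi_j'\in M(\Pi')$. These generate $M(\Pi')$ by Nakayama's lemma. Define $\zeta_l'$ from the $\xi'_j$ as $\zeta_l$ was defined from the $\xi_j$. Then $I_l\zeta_l'\subset p^nM(\Pi')$.

By Lemma \ref{lem:action},
\[
S(\sigma_2)=\max_j\|\Phi(\xi_j')\|\leq C\max_j\|\Phi(u_j\xi_j')\| .
\]
So by Lemma \ref{lem:adapted}(ii) there is an index $l$ such that $F=\Phi(\zeta_l')|_{N_m}$ satisfies $S(\sigma_2)\leq C\|F\|$. The same lemma gives $\|F\|_{\sigma_i}\leq CS(\sigma_i)$ for $i=1,3$. By Lemma \ref{lem:growth} and \eqref{eq:compare},
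\begin{equation}\label{eq:degree}
\log|F|_0-\log|F|_{-2}\geq ch-C,\qquad\log|F|_\gamma-\log|F|_0\leq Ch+C .
\end{equation}
Next, $y_l\cdot F=\Phi(y_l\zeta_l')|_{N_m}$ has norm at most $Cp^{-n}\|F\|$. Since $n-2R\Delta\geq4\Delta$, it follows that
\[
\|P_l\cdot F\|\leq Cp^{-4\Delta}\|F\| .
\]

Let $f\in U$ be the sum of the components of $F$ of degree at most $(n+Ch+C)/\gamma$. By \eqref{eq:degree} we have $\|F-f\|\leq p^{-n}\|F\|$, and \eqref{eq:degree} also holds for $f$. Moreover $|d\kappa(\theta)-d\kappa_0(\theta)|\leq Cp^{-n}$. Write $P_l=\sum_ja_{l,j}\theta^j$, so that $\max_j|a_{l,j}|_0\geq c\,p^{-3\Delta}$. We obtain
\begin{equation}\label{eq:ode}
\Bigl|\sum_{j=0}^ea_{l,j}\bigl(\partial-d\kappa_0(\theta)\bigr)^jf\Bigr|_0\leq Cp^{-\Delta}\,|f|_0\max_j|a_{l,j}|_0 .
\end{equation}
The operator in \eqref{eq:ode} depends only on $n$ and $l$.

Now fix $A$, and suppose that for infinitely many $n$ each of the $k$ intervals $[A^in,2A^in]$ meets $\Sigma_n$. For such $n$ we get $k$ elements $f\in U$ of degree $O(n)$, and $e+1$ of them have the same index $l$. After passing to an infinite subset of the $n$, we may assume that the corresponding $e+1$ values of $i$ do not depend on $n$. By \eqref{eq:degree}, the element coming from the $i$-th interval satisfies
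\[
\log|f|_0-\log|f|_{-2}\geq\tfrac12cA^in,\qquad\log|f|_\gamma-\log|f|_0\leq3CA^in
\]
for large $n$. If $A$ is large, the intervals $[cA^i/4,\ 3CA^i/\gamma]$ are pairwise disjoint. Together with \eqref{eq:ode}, this contradicts Lemma \ref{lem:ode} of the appendix.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:global}
We return to the global setting. The space $\Hom_J^{\mathrm{cont}}(\cA_\kappa,\Pi)$ is the space of automorphic forms of level $K^pJ$ with values in the distributions of weight $\kappa$. Each $f\in\cA_\kappa$ can be written uniquely as $\sum_gg\,s_*f_g$, where $g$ runs over representatives of $J_N/sJ_Ns^{-1}$. The operator $U_p$ is given by
\[
(U_p\iota)(f)=\sum_gg\,s\,\iota(f_g).
\]
In particular $(U_p\iota)(s_*f)=s\,\iota(f)$. So an eigenvector for $\TT$ and $U_p$, with eigenvalues $\lambda$ and $\alpha\neq0$, is a refinement of $\Pi[\lambda]$ of slope $v_p(\alpha)$.

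The eigenvariety $\cE$ is built from these spaces and operators; see \cite{Buz, AS, Han}, and \cite{Loe} for the dual construction with functions in place of distributions. We use the following standard properties.
\begin{enumerate}
\item[(E1)] The weight and the $U_p$-eigenvalue define a finite morphism $\cE\to\cW\times\mathbb{G}_m$.
\item[(E2)] The eigenvalues of $\TT$ and $U_p$ are analytic functions on $\cE$, bounded by $1$. At each $E$-point they are the eigenvalues of an eigenvector of the corresponding weight.
\end{enumerate}

Let $\psi$ be as in the theorem, and let $x$ be the coordinate on $\DD$. A function on $\DD^*$ bounded by $1$ has no negative terms in its Laurent expansion, so it lies in $\OO\langle x\rangle$. Pulling back along $\psi$, we obtain $\alpha\in\OO\langle x\rangle$, a homomorphism $\lambda:\TT\to\OO\langle x\rangle$, and a character $\kappa:J\cap T\to\OO\langle x\rangle^\times$. For $x\in\OO$ we therefore have $\lambda_x\equiv\lambda_0$ and $\kappa_x\equiv\kappa_0$ modulo $x$.

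\begin{lemma}\label{lem:congruent}
There is an integer $c_1\geq0$ such that $\Pi[\lambda_x]$ is congruent to $\Pi[\lambda_0]$ modulo $p^n$ whenever $x\in p^{n+c_1}\OO$.
\end{lemma}
\begin{proof}
Let $M_x$ be the largest quotient of $M(\Pi)$ on which $\TT$ acts through $\lambda_x$. By duality, $M(\Pi[\lambda_x])$ is the quotient of $M_x$ by its torsion. As $M_0$ is Noetherian, its torsion is killed by some $p^{c_1}$. We have $M_x/p^{n+c_1}=M_0/p^{n+c_1}$, so $M_0$ surjects onto $M(\Pi[\lambda_x])/p^{n+c_1}$. The image of the torsion of $M_0$ is killed by $p^{c_1}$, and hence vanishes modulo $p^n$.
\end{proof}

Suppose that $\alpha(0)=0$. Since $\alpha$ has no zero on $\DD^*$, there are an integer $c_2\geq1$ and a constant $c_3$ with $v_p(\alpha(p^j))=c_2j+c_3$ for large $j$. Take $\Pi_0=\Pi[\lambda_0]$ in Theorem \ref{gap}. By (E2) and Lemma \ref{lem:congruent}, for large $n$ the set $\Sigma_n$ contains $c_2j+c_3$ for every integer $j\geq n+c_1$. If $A>c_2$ and $n$ is large, it therefore meets every interval $[A^in,2A^in]$ with $i\geq1$. This contradicts Theorem \ref{gap}. Hence $\alpha(0)\neq0$.

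Thus $(\kappa,\alpha)$ defines a morphism $\DD\to\cW\times\mathbb{G}_m$. By (E1), the pullback of $\cE$ along it is the spectrum of a finite $\OO(\DD)$-algebra, and $\psi$ gives a homomorphism from this algebra to $\OO(\DD^*)$. The functions in the image are integral over $\OO(\DD)$, hence bounded, hence in $\OO(\DD)$. This gives the extension of $\psi$. It is unique because $\cE$ is separated. \qed

\subsection{Proof of Corollary \ref{cor}}\label{sec:rec}
Let $V$ be an irreducible algebraic representation of $\bG_E$, and let $\mu_V\in\ft_E^*$ be its highest weight plus half the sum of the positive roots. An eigensystem $\lambda:\TT\to\overline{\QQ}_p$ is \emph{classical of weight $V$} if it occurs in $\Hom_{K'}(V,\Pi)$ for some compact open $K'\subset G$. The algebra $\TT$ acts semisimply on these finite-dimensional spaces. The following is a weak form of the reciprocity conjecture in \cite{BG}.

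\begin{defn}
We say that $\bG$ satisfies (R) if there are
\begin{itemize}
\item a number field $F$, a finite set $\Sigma$ of its places, and an integer $q$;
\item monic polynomials $P_v\in\TT[Y]$ of degree $q$, for $v$ in a set of places of $F$ of density one;
\item for each $\tau:F\to E$, a Weyl-invariant polynomial $Q_\tau=\prod_{i=1}^q(Y-\ell_{\tau,i})$, where the $\ell_{\tau,i}$ are affine functions on $\ft_E^*$ whose linear parts together span $\ft_E$;
\end{itemize}
such that the following holds. To each classical $\lambda$ of weight $V$ is attached a continuous representation $\mathrm{Gal}(\overline{F}/F)\to\mathrm{GL}_q(\overline{\QQ}_p)$, unramified outside $\Sigma$, whose Frobenius at $v$ has characteristic polynomial $\lambda(P_v)$ and whose $\tau$-Hodge--Tate weights are the $\ell_{\tau,i}(\mu_V)$.
\end{defn}

By Theorem \ref{main}, the corollary follows from the next lemma. The argument is due to Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS25}. We repeat it because our hypotheses are phrased differently.

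\begin{lemma}
Assume {\rm(R)}. For every $\lambda:\TT\to\OO$, the space $\Pi[\lambda]^{\la}$ is killed by an ideal of finite codimension in $Z(\fg)$.
\end{lemma}
\begin{proof}
Through the Harish-Chandra isomorphism, the coefficients of the $Q_\tau$ are elements of $Z(\fg)$, and $Z(\fg)$ is finite over the algebra they generate. So it suffices to show that they act on $\Pi[\lambda]^{\la}$ by scalars.

The group $K$ is torsion-free and $\bG(\mathbb{R})$ is compact, so $M(\Pi)\cong\Lambda^a$ for some $a$. Polynomial functions are dense in the locally analytic functions on $K$. Hence the $K$-algebraic vectors are dense in $\Pi^{\la}$ and in $\Pi$. In particular the closure of $\TT$ in $\mathrm{End}_\Lambda(M(\Pi))$, which is compact, embeds in the product of its classical specializations. By the Chebotarev density theorem, the Galois representations in (R) are interpolated by a continuous determinant with values in this closure. The closed subalgebra $\mathcal{R}$ generated by the coefficients of its characteristic polynomials is a finite product of complete local Noetherian rings \cite{Che}. Let $\mathcal{R}^{\rig}$ be the ring of functions on its rigid generic fiber. By \cite{PQ}, there are polynomials $S_\tau\in\mathcal{R}^{\rig}[Y]$ which specialize at each point to the $\tau$-Sen polynomial of the corresponding representation.

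The ring $\mathcal{R}$ acts by matrices over $\Lambda$, and a power of its Jacobson radical acts by matrices over $\fm$. These matrices are topologically nilpotent for every $\|\cdot\|_\sigma$. So the action of $\mathcal{R}$ on $\Pi^{\la}$ extends continuously to $\mathcal{R}^{\rig}$. By (R) and semisimplicity, the coefficients of $Q_\tau$ and of $S_\tau$ act in the same way on the $K$-algebraic vectors. By density they act in the same way on $\Pi^{\la}$. On $\Pi[\lambda]^{\la}$, the ring $\mathcal{R}^{\rig}$ acts by scalars.
\end{proof}

\appendix
\section{Appendix: Approximate solutions of differential equations}
We keep the graded algebra $U$, the derivation $\partial$ and the norms $|\cdot|_\rho$ of Section 4.1. These norms are multiplicative, by Lemma \ref{lem:gr} and Gauss's lemma. The result below is a quantitative relative of the uniqueness of $p$-adic exponents \cite{CMe}. We prove it by passing to a differential valuation in the spirit of \cite{Ros}.

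\begin{lemma}\label{lem:ode}
Fix $e\geq0$, $c_0\in E$, real numbers $\gamma,\gamma'>0$, and pairwise disjoint intervals $[l_i,l_i']$ for $0\leq i\leq e$. It is impossible to find, for infinitely many $n$, elements $a_0,\dots,a_e\in U$, not all zero, and nonzero elements $f_0,\dots,f_e\in U$, all of degree $O(n)$, such that for every $i$
\begin{enumerate}
\item[(i)] $\bigl|\sum_ja_j(\partial+c_0)^jf_i\bigr|_0\leq p^{-\gamma'n}\,|f_i|_0\max_j|a_j|_0$;
\item[(ii)] $\log|f_i|_0-\log|f_i|_{-2}\geq2l_in$ and $\log|f_i|_\gamma-\log|f_i|_0\leq\gamma\,l_i'n$.
\end{enumerate}
\end{lemma}

We begin with some remarks on fractions. The dimension of the space of elements of $U$ of degree at most $j$ is asymptotic to a constant times $j^d$. Counting dimensions, we find a constant $C$ such that any two nonzero elements of degree at most $j$ have a nonzero common left multiple of degree at most $Cj$. Let $\cK$ be the skew field of fractions of $U$. The norms $|\cdot|_\rho$ and the derivation $\partial$ extend to $\cK$, and $|\partial y|_\rho\leq|y|_\rho$.

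Say that $y\in\cK$ has \emph{size at most $j$} if $y=g^{-1}f$ with $f$ and $g$ of degree at most $j$. Sums, products, inverses and derivatives of such elements have size $O(j)$. If $y\neq0$ has size at most $j$, then $\rho\mapsto\log|y|_\rho$ is a difference of two convex piecewise affine functions with integer slopes in $[0,j]$.

\begin{lemma}\label{lem:derivative}
Let $y=g^{-1}f\neq0$. Suppose that $|f|_\rho$ and $|g|_\rho$ are each attained by a single homogeneous component, of degrees $j_f$ and $j_g$. If $j=j_f-j_g$ is nonzero, then $|\partial y|_\rho\geq p^{-v_p(j)}|y|_\rho$.
\end{lemma}
\begin{proof}
Let $\Gamma:U\to U[[z]]$ be the homomorphism which multiplies the component of degree $i$ by $(1+z)^i$. It extends to $\Gamma:\cK\to\cK[[z]]$, and
\[
(1+z)\frac{d}{dz}\Gamma(y)=\Gamma(\partial y).
\]
Measure power series by the supremum of the norms $|\cdot|_\rho$ of their coefficients. For nonzero $a\in U$, the series $a^{-1}\Gamma(a)$ has norm $1$ and constant term $1$, so its inverse has norm $1$ too. Hence $\Gamma$ does not increase norms on $\cK$. Writing $\Gamma(y)=\sum y_iz^i$, we deduce that $|iy_i|_\rho\leq|\partial y|_\rho$ for all $i$.

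By the assumption on $f$ and $g$, the series $\Gamma(y)-(1+z)^jy$ has norm less than $|y|_\rho$. For $i=p^{v_p(j)}$ the coefficient $\binom ji$ is a $p$-adic unit, and so $|y_i|_\rho=|y|_\rho$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
Suppose that such elements exist, and fix a nonprincipal ultrafilter on the infinite set of $n$. Consider the ring of sequences $y=(y_n)$ in $\cK$ such that $y_n$ has size $O(n)$. It is stable under $\partial$. Put
\[
\ell_y(\rho)=\lim\frac1n\log|y_n|_\rho\in[-\infty,\infty],
\]
the limit being taken along the ultrafilter. Either $\ell_y$ is identically $+\infty$ or identically $-\infty$, or it is a difference of two convex Lipschitz functions.

Let $\mathbf{k}$ be the quotient of the ring $\{y:\ell_y(0)\leq0\}$ by the ideal $\{y:\ell_y(0)<0\}$. It is a skew field with a derivation $\partial$, and it contains $E$ as a central subfield of constants. For nonzero $y\in\mathbf{k}$, the germ of $\ell_y$ at $0$ does not depend on the representative. Let $\deg y$ be its right derivative at $0$. Then $\deg(yy')=\deg y+\deg y'$. A sum of nonzero elements of distinct degrees is nonzero, because for small $\rho>0$ the term of largest degree dominates, and the functions $\ell$ are continuous.

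We claim that nonzero constants of $\mathbf{k}$ have degree $0$. Suppose that $\deg y\neq0$, and choose $C$ such that $y_n$ and $\partial y_n$ have size at most $Cn$. Let $\rho>0$ be small. Then $|y_n|_\rho\neq|y_n|_0$ for all $n$ in a set belonging to the ultrafilter. For these $n$ there is $\rho_n\in(0,\rho)$ at which Lemma \ref{lem:derivative} applies, with $j\neq0$ and $-Cn\leq j\leq Cn$. Thus
\[
|\partial y_n|_{\rho_n}\geq\frac1{Cn}\,|y_n|_{\rho_n},
\]
and so $\ell_{\partial y}(0)\geq-2C\rho$. Letting $\rho\to0$, we get $\partial y\neq0$ in $\mathbf{k}$. This proves the claim. It follows that nonzero elements of distinct degrees are right linearly independent over the constants.

Multiply each $f_i$ by a power of $p$, and all the $a_j$ by a common power of $p$, so that $|f_i|_0$ and $\max_j|a_j|_0$ lie in $(p^{-1},1]$. We obtain elements of $\mathbf{k}$, which we denote by the same letters. By (i), the $f_i$ are killed by the nonzero operator $\sum_ja_j(\partial+c_0)^j$, which has order at most $e$. By (ii) and convexity, $\deg f_i\in[l_i,l_i']$. So this operator has $e+1$ solutions that are independent over the constants.

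On the other hand, in any skew field with a derivation, the solutions of a nonzero operator of order at most $e$ form a right vector space of dimension at most $e$ over the constants. This follows by induction on $e$. Indeed, if $y_0\neq0$ is a solution, then $y\mapsto\partial(y_0^{-1}y)$ has a one-dimensional kernel, and it sends solutions to solutions of a nonzero operator of order at most $e-1$. This contradiction proves the lemma.
\end{proof}

\begin{thebibliography}{DPS25}
\bibitem[AS]{AS} A. Ash and G. Stevens, \emph{$p$-adic deformations of arithmetic cohomology}, preprint, 2008.
\bibitem[Bj]{Bj} J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math. 1404, Springer, 1989, 137--173.
\bibitem[Buz]{Buz} K. Buzzard, \emph{Eigenvarieties}, London Math. Soc. Lecture Note Ser. 320, 2007, 59--120.
\bibitem[BC]{BC} K. Buzzard and F. Calegari, \emph{The 2-adic eigencurve is proper}, Doc. Math., Extra Volume (2006).
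\bibitem[BG]{BG} K. Buzzard and T. Gee, \emph{The conjectural connections between automorphic representations and Galois representations}, London Math. Soc. Lecture Note Ser. 414, 2014.
\bibitem[Cal]{Cal} F. Calegari, \emph{The Coleman--Mazur eigencurve is proper at integral weights}, Algebra Number Theory 2 (2008), 209--215.
\bibitem[ChM]{ChM} J.-Y. Charbonnel and A. Moreau, \emph{Nilpotent bicone and characteristic submodule of a reductive Lie algebra}, Transform. Groups 14 (2009).
\bibitem[Che]{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. 414, 2014.
\bibitem[CMe]{CMe} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. 146 (1997).
\bibitem[CM]{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, London Math. Soc. Lecture Note Ser. 254, 1998, 1--113.
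\bibitem[DL13]{DL13} H. Diao and R. Liu, \emph{On properness of the eigencurve}, arXiv:1309.0577.
\bibitem[DL16]{DL16} H. Diao and R. Liu, \emph{The eigencurve is proper}, Duke Math. J. 165 (2016).
\bibitem[DPS23]{DPS23} G. Dospinescu, V. Pa\v{s}k\={u}nas and B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. Reine Angew. Math. 801 (2023).
\bibitem[DPS25]{DPS25} G. Dospinescu, V. Pa\v{s}k\={u}nas and B. Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. (2025); arXiv:2012.01041.
\bibitem[Gin]{Gin} V. Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).
\bibitem[Gue]{Gue} L. Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).
\bibitem[Han]{Han} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. Reine Angew. Math. 730 (2017).
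\bibitem[Hat]{Hat} S. Hattori, \emph{On a properness of the Hilbert eigenvariety at integral weights: the case of quadratic residue fields}, preprint, 2016.
\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie Theory, Progr. Math. 228, Birkh\"auser, 2004.
\bibitem[LvO]{LvO} H. Li and F. van Oystaeyen, \emph{Zariskian Filtrations}, Kluwer, 1996.
\bibitem[Loe]{Loe} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. London Math. Soc. 102 (2011).
\bibitem[PQ]{PQ} V. Pa\v{s}k\={u}nas and J. Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, preprint, 2025.
\bibitem[Ros]{Ros} M. Rosenlicht, \emph{Differential valuations}, Pacific J. Math. 86 (1980).
\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003), 145--196.
\bibitem[Ses]{Ses} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).
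\bibitem[Shi]{Shi} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).
\bibitem[Sor]{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units}, arXiv:2602.08856.
\bibitem[Ye]{Ye} L. Ye, \emph{A modular proof of the properness of the Coleman--Mazur eigencurve}, arXiv:2010.10705.
\bibitem[Zhu]{Zhu} Y. Zhu, \emph{Properness of the cuspidal Hilbert eigenvariety}, arXiv:2610.12605.
\end{thebibliography}

\end{document}
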